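\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\def\e{\varepsilon}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\G{\mathcal{G}}
\def\bb{\mathbf{b}}
\def\xx{\mathbf{x}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Recurrence, dimensions and zero Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that zero Lyapunov exponents add at least one full unit to the dimension and to the recurrence rate of an ergodic measure of a smooth diffeomorphism, unless the stable and unstable manifolds are jointly integrable to infinite order. Outside this integrable case, a measure with a single zero exponent is exact dimensional and its dimension is given by return times.
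\end{abstract}
\maketitle

\section{Introduction}

Kac's theorem suggests that the time a point needs to come back to a small ball should be the inverse of the measure of the ball. For a map $f$ with an ergodic measure $\mu$, let
$$
\tau_r(x)=\min\{k>0: d(f^kx,x)<r\}.
$$
The problem is to compare the recurrence rate and the local dimension,
\begin{equation}\label{rates}
R(x)=\lim_{r\to0}\frac{\log\tau_r(x)}{-\log r}
\qquad\hbox{and}\qquad
d_\mu(x)=\lim_{r\to0}\frac{\log\mu(B_r(x))}{\log r},
\end{equation}
and first of all to decide whether these limits exist. Saussol, Troubetzkoy and Vaienti \cite{stv} proved that for a large class of interval maps positive entropy is all that is needed: both limits equal the entropy divided by the Lyapunov exponent. In higher dimension the equality $R=d_\mu$ was obtained for equilibrium states on basic sets \cite{bs} and for rapidly mixing systems \cite{s}. The existence of $d_\mu$, or exact dimensionality, was proved for hyperbolic measures by Young \cite{y} on surfaces and by Barreira, Pesin and Schmeling \cite{bps} in general.

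Much less is known when some exponents vanish. Let $E^c$ be the corresponding Oseledets bundle, and let $d^u,d^s$ be the dimensions of $\mu$ along unstable and stable manifolds. Ledrappier and Young \cite{ly} proved that
\begin{equation}\label{LY}
\overline d_\mu(x)\le d^u+d^s+\dim E^c ,
\end{equation}
while in the general lower bound of Ben Ovadia and Rodriguez Hertz \cite{br} the bundle $E^c$ contributes nothing. The gap is real. The local dimension may fail to exist \cite{lm,ks1,sad}, and the recurrence rate may differ from it even for mixing systems \cite{grs}.

Our main result (Theorem~\ref{thm:main}) is that, for $C^\infty$ diffeomorphisms and measures with one zero exponent, these failures can occur in only one geometric situation. We call $\mu$ \emph{flat} if the small quadrilaterals formed by stable and unstable manifolds of typical points close up to infinite order. If $\mu$ is not flat, then both limits in \eqref{rates} exist and
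$$
R(x)=d_\mu(x)=d^u+d^s+1 .
$$
With several zero exponents the right hand side is still a lower bound, and \eqref{LY} is an equality as soon as $E^c$ has no proper invariant subbundle. The dimension of the manifold is arbitrary. We assume no mixing, no domination and no product structure, and the conditional measures in the central direction may be atomic.

We then show that large enough measures of contact diffeomorphisms are never flat (Theorem~\ref{thm:contact}). In dimension three positive entropy suffices, as it does on the interval. For example, every closed set of positive entropy $h$ which is invariant under the time one map of the geodesic flow of a hyperbolic surface has Hausdorff dimension $1+2h$, whether or not it is invariant under the flow.

The proof follows the entropy of the central coordinate along an orbit. This entropy cannot decrease and is bounded, so at some time it stops growing. At that time the law of the central coordinate is almost invariant under the translations which measure the failure of quadrilaterals to close. Smoothness forces these translations to occur at nearly all scales, and so the entropy is maximal (Theorem~\ref{thm:growth}).

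Several of the ideas come from elsewhere. Invariance is obtained from commutators in the high entropy method of Einsiedler and Katok \cite{ek}. Theorem~\ref{thm:growth} is modelled on the growth of entropy under convolution \cite{lmp,ho}. Non-flatness is a variant of the quantitative non-integrability of \cite{ka,epz}, and the study of such conditions through normal forms and jets is taken from \cite{tz,epz,befr}. Return times are bounded below by coding, as in \cite{ow,stv}, and the hyperbolic directions are treated by an entropy version of the counting in \cite{bps}.

Throughout, a bar below or above $R$ or $d_\mu$ means that the limit is replaced by a lower or upper limit. We write $H$ for Shannon entropy and $I$ for mutual information.

\section{Quadrilaterals}\label{sec:quad}

\subsection{Preliminaries}

Let $f$ be a $C^\infty$ diffeomorphism of a closed Riemannian manifold $M$ and $\mu$ an ergodic measure with entropy $h$. Let $E^u\oplus E^c\oplus E^s$ be the Oseledets splitting according to the sign of the exponents. Fix $\lambda>0$ smaller than the modulus of every non-zero exponent. We denote by $W^s_\delta(x)$ the ball of radius $\delta$ in the stable manifold $W^s(x)$ for its intrinsic metric. Every stable object has an unstable counterpart, obtained by replacing $f$ with $f^{-1}$.

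\begin{definition}
The measure $\mu$ is \emph{flat} if for every $k$ there are sets $\Lambda$ of measure arbitrarily close to $1$ such that, for all sufficiently small $\delta$,
$$
\dist\big(W^u_{\sqrt\delta}(y),W^s_{\sqrt\delta}(z)\big)\le\delta^k
$$
whenever $x,y,z\in\Lambda$, $y\in W^s_\delta(x)$ and $z\in W^u_\delta(x)$.
\end{definition}

By \cite{ly} there is a measurable partition $\xi^s$ such that $\xi^s(x)$ is a neighborhood of $x$ in $W^s(x)$ and the partitions $\xi^s_i=f^i\xi^s$ increase to the partition into points. Its conditional measures $\mu^s_x$ satisfy almost everywhere
\begin{equation}\label{smb}
\lim_{i\to\infty}-\frac1i\log\mu^s_x(\xi^s_i(x))=h,\qquad
\lim_{r\to0}\frac{\log\mu^s_x(W^s_r(x))}{\log r}=d^s .
\end{equation}

Sections~\ref{sec:quad} and~\ref{sec:growth} involve countably many measurable functions and almost sure limits. By the theorems of Lusin and Egorov there are compact sets $\Gamma$, of measure arbitrarily close to $1$, on which all these functions are continuous and all these limits are uniform. We call them \emph{uniform sets}. The list includes the inner radii of the atoms, and the sizes and all $C^k$ norms of the local invariant manifolds. We also require that $E^u$ and $E^s$ be H\"older continuous on $\Gamma$ \cite{abf}.

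Let $x,y,z\in\Gamma$ be close to each other. In exponential coordinates at $x$, the local manifolds $W^u(y)$ and $W^s(z)$ are graphs of small slope over $E^u_x$ and $E^s_x$. Near $x$ there is thus a unique pair of points, one on each, whose difference lies in $E^c_x$. We denote this difference by $\Delta_x(y,z)$. We say that $(x,y,z)$ is a \emph{triple of depth $(i,j)$} if $y\in\xi^s_i(x)$, $z\in\xi^u_j(x)$ and
$$
x,\ y,\ z,\ f^{-i}x,\ f^{-i}y,\ f^jx,\ f^jz\in\Gamma .
$$

\subsection{Finite rank approximation}

The function $\Delta_x$ need not be smooth, but up to any given order it has finite rank. The following statement is proved in the appendix.

\begin{proposition}\label{pro:rank}
Let $k\ge1$. One can attach measurably to almost every atom of $\xi^s$ a finite dimensional space of measurable functions on that atom, taken modulo constants and null sets. Writing $V^s_x$ for the space attached to $\xi^s(x)$, and $V^u_x$ for its unstable counterpart, we have:
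\begin{enumerate}
\item There are measurable norms $\|\cdot\|_x$ and a constant $B\ge2$ such that $F\mapsto F\circ f$ is an isomorphism $V^s_x\to V^s_{f^{-1}x}$ with
$$
B^{-1}\|F\|_x\le\|F\circ f\|_{f^{-1}x}\le e^{-\lambda}\|F\|_x .
$$
\item There is a measurable tensor $\Theta_x\in V^s_x\otimes V^u_x\otimes E^c_x$ such that, given a uniform set, all triples of sufficiently large depth $(i,j)$ satisfy
$$
|\Delta_x(y,z)-\Theta_x(y,z)|\le Ce^{-k\lambda\min(i,j)} .
$$
Here $\Theta_x$ is evaluated with the representatives vanishing at $x$.
\end{enumerate}
\end{proposition}

Put $\|F\|_{x,i}=\|F\circ f^i\|_{f^{-i}x}$. Let $\|\Theta_x\|_{i,j}$ be the tensor norm defined by $\|\cdot\|_{x,i}$ on $V^s_x$ and $\|\cdot\|_{x,j}$ on $V^u_x$. For $y,y'$ in one atom let $\langle y,y'\rangle$ be the functional $F\mapsto F(y)-F(y')$. To define it for all pairs of points outside a null set, choose measurably a basis of functions on each atom. We call \emph{atom norm} the norm making this basis orthonormal. On a uniform set the functionals $\langle y,y'\rangle$ are bounded and $\|\cdot\|_x$ is comparable to the atom norm. In particular, triples of depth $(i,j)$ satisfy
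\begin{equation}\label{upper}
|\Theta_x(y,z)|\le C\|\Theta_x\|_{i,j}.
\end{equation}

\begin{lemma}\label{lem:span}
There are sets $G_D$, with $\mu(G_D)\to1$ as $D\to\infty$, such that for $x\in G_D$ the following holds. The norm $\|\cdot\|_x$ is within a factor $\sqrt D$ of the atom norm. If $\mu^s_x(E)>1-1/D$, then the closed convex hull of the functionals $\langle y,y'\rangle$ of norm less than $D$, with $y,y'\in E$, contains the ball of radius $1/D$ of the dual of $V^s_x$.
\end{lemma}

\begin{proof}
If $\|F\|_x=1$ then $F$ is not almost surely constant. So for $D$ large the set of pairs with $\|\langle y,y'\rangle\|_x<D$ and $F(y)-F(y')>1/D$ has $\mu^s_x\times\mu^s_x$ measure greater than $2/D$. This condition is open in $F$, hence one $D=D(x)$ serves for the whole unit sphere. Each of these sets of pairs meets $E\times E$, and we conclude by duality.
\end{proof}

\subsection{The leading term}

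\begin{proposition}\label{pro:lead}
If $\mu$ is not flat, there is $\kappa>0$ with the following property. Let $0<\e<1/(2\kappa)$ and $k=\lceil2/(\lambda\e)\rceil$. Then there are $\chi\in[\lambda,\kappa]$ and a non-zero measurable $Df$-invariant subbundle $E'\subset E^c$ such that, if $\alpha\ge\e$, $\chi(\alpha+\e)\le1$, $i=\alpha n+o(n)$ and $j=\e n+o(n)$, then for almost every $x$ and every covector $\omega$ on $E^c_x$
$$
\|\omega\circ\Theta_x\|_{i,j}\le e^{-\chi(\alpha+\e)n+o(n)},
$$
with equality if $\omega$ does not vanish on $E'_x$.
\end{proposition}

In particular $E^c\ne0$. Also $h>0$, since otherwise the atoms of $\xi^s$ are points and $\Theta=0$.

\begin{proof}
Oseledets' theorem for $V^s$ and $V^u$ splits $\Theta_x$ into components indexed by pairs of contraction rates $\chi,\chi'\ge\lambda$. We have
$$
\|\Theta_x\|_{i,j}=e^{-\psi_x(\alpha,\e)n+o(n)},
$$
where $\psi_x(\alpha,\e)$ is the minimum of $\chi\alpha+\chi'\e$ over the non-zero components.

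Let $k_0$ be an exponent for which flatness fails, let $A\ge2$ bound $\|Df^{\pm1}\|$, and put $\kappa=5k_0\log A$. Note that $k\lambda\ge\kappa$. We claim that $\psi_x(1,1)\le\kappa$ on a set of positive measure. Suppose not. Take a uniform set $\Gamma$ of measure close to $1$, and a large subset $\Lambda$ on which the forward and backward Birkhoff averages of $1_\Gamma$ converge uniformly. Let $x,y,z\in\Lambda$ be as in the definition of flatness, and $i_0=|\log\delta|/(4\log A)$. Up to time $2i_0$ the backward iterates of $x,y$ and the forward iterates of $x,z$ stay $\sqrt\delta$-close along their leaves. Hence $(x,y,z)$ is a triple of depth $(i,i)$ for some $i\in[i_0,2i_0]$. By Proposition~\ref{pro:rank}.b and \eqref{upper}, $|\Delta_x(y,z)|\le Ce^{-\kappa i_0}=o(\delta^{k_0})$, a contradiction.

Now take $\alpha\ge\e$ for which the finitely many numbers $\chi\alpha+\chi'\e$ are distinct, and suppose that $\psi=\psi_x(\alpha,\e)\le1$. We show that the minimizing component is equivariant. The image under $f$ of the segment defining $\Delta_x(y,z)$ makes an angle $O(\delta)$ with $E^c_{fx}$, where $\delta=d(x,y)+d(x,z)$. Therefore
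$$
\Delta_{fx}(fy,fz)=Df\,\Delta_x(y,z)+O\big(\delta|\Delta_x(y,z)|\big).
$$
Let $\Theta'_x=Df^{-1}\Theta_{fx}(f\cdot,f\cdot)$. For triples of depth $(i,j)$ with $fx,fy,fz\in\Gamma$ we get
\begin{equation}\label{equiv}
|(\Theta'_x-\Theta_x)(y,z)|\le e^{-\min(2,\,\psi+\lambda\e)n+o(n)} .
\end{equation}
Fix $D$ large and then $\Gamma$ of measure very close to $1$. By the ergodic and martingale theorems, for almost every $x\in\Gamma\cap f^{-1}\Gamma$ we can choose $i=\alpha n+o(n)$ so that $f^{-i}x\in G_D\cap\Gamma$ and the admissible $y$ fill a proportion greater than $1-1/D$ of $\xi^s_i(x)$. We choose $j$ in the same way. By Lemma~\ref{lem:span} the bound \eqref{equiv} then holds for $\|\Theta'_x-\Theta_x\|_{i,j}$. So $\Theta'_x$ and $\Theta_x$ have the same minimizing component.

By ergodicity, if $\psi_x(\alpha,\e)\le1$ with positive probability, the minimizing component is an almost everywhere non-zero invariant section. It lies in a bundle with Lyapunov exponent $\chi-\chi'$, so $\chi=\chi'$ by Poincar\'e recurrence. This applies for $\alpha$ close to $\e$ and gives a pair $(\chi,\chi)$ with $\chi\le\kappa$. It then applies to every $\alpha$ as above with $\chi(\alpha+\e)\le1$. The order between two diagonal pairs does not depend on $\alpha$, so the minimizing pair is always $(\chi,\chi)$. The excluded values of $\alpha$ follow by continuity. Let $E'_x$ be the span of the values of this component.
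\end{proof}

\section{No small entropy}\label{sec:growth}

In this section we show that a random vector whose law is insensitive to translation by the values of functions in $V^s$ has almost maximal entropy. Fix $k$ and a uniform set $\Gamma$, and write $\xi_i=\xi^s_i$. A random point $z$ is \emph{$(\delta,N)$-spread} if it takes values in $\Gamma\cap\Xi$ for a single atom $\Xi$ of $\xi^s$ and
$$
H(\xi_N(z))\ge(h-\delta)N .
$$
By \eqref{smb} this entropy is at most $(h+o(1))N$. Let $\B_i(z)$ be the dual unit ball of $\|\cdot\|_{z,i}$. In the three statements below, $N$ is large in terms of $\Gamma$ and the constants.

\begin{lemma}\label{lem:tilt}
For every $\e>0$ there is $D$, and then for every $\eta>0$ there are $m$ and $\delta>0$, with the following property. Let $z$ be $(\delta,N)$-spread and let $i$ be independent of $z$ and uniform in $\{0,\dots,N-m\}$. Suppose that some atoms of each $\xi_{i+m}$ are marked, and that $\xi_{i+m}(z)$ is marked with probability at most $\delta$. Then with probability at least $1-\e$ we have $f^{-i}z\in G_D$, and there is a set $E\subset\xi_i(z)$ such that
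\begin{enumerate}
\item the functionals $\langle y,y'\rangle\in D\B_i(z)$ with $y,y'\in E$ have a closed convex hull containing $D^{-1}\B_i(z)$;
\item for $y\in E$ the atom $A=\xi_{i+m}(y)$ is unmarked and has positive probability, and the law of $z$ conditioned on $A$ gives mass at least $1-\eta$ to $\{z':\langle z',y\rangle\in\eta\B_i(z)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $D$ with $\mu(G_D)>1-\e/2$, and let $\eta'>0$. Since $\xi_m$ increases to the partition into points, there are $m$ and a set $G'$ with $\mu(G')>1-\eta'$ such that $\langle y,y'\rangle$ has atom norm at most $\eta/D$ whenever $y,y'\in G'$ lie in one atom of $\xi_m$.

Call an atom $A$ of $\xi_{i+m}$ usable if it is unmarked, has positive probability, and $z\in f^iG'$ with probability at least $1-\eta$ given $A$. Let $E$ be the part of $f^iG'\cap\xi_i(z)$ covered by usable atoms, and let $\mu_{i,z}$ be the conditional measure of $\mu$ on $\xi_i(z)$. If $f^{-i}z\in G_D$ then (b) holds. By Lemma~\ref{lem:span} so does (a), provided $\mu_{i,z}(E)>1-1/D$.

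The Birkhoff averages of $1_{G_D}$, $1_{G'}$ and $x\mapsto\mu^s_x(G')$ converge uniformly on $\Gamma$. So, up to $o(1)$, the probability that $f^{-i}z\notin G_D$ is at most $\e/2$, the expectation of $1-\mu_{i,z}(f^iG')$ is at most $\eta'$, and the probability that $\xi_{i+m}(z)$ is not usable is at most $\delta+\eta'/\eta$.

By \eqref{smb} the relative entropy of the law of $\xi_N(z)$ with respect to the conditional measure on $\Xi$ is at most $(\delta+o(1))N$. By the chain rule and Pinsker's inequality, the law of $\xi_{i+m}(z)$ given $\xi_i(z)$ differs from its law under $\mu_{i,z}$ by $O(\sqrt{m\delta})+o(1)$ in expected total variation. Choosing $\eta'$ and then $\delta$ small, we make the expectation of $1-\mu_{i,z}(E)$ less than $\e/(4D)$. Markov's inequality ends the proof.
\end{proof}

\begin{lemma}\label{lem:remez}
For every $\e>0$ there is $\delta>0$ such that, if $z$ is $(\delta,N)$-spread and $F$ has atom norm $1$, then $F(z)$ lies in any given interval of length $2B^{-2N}$ with probability at most $\e$.
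\end{lemma}

\begin{proof}
Otherwise, conditioned on this event, $z$ is $(2\delta/\e,N)$-spread. Apply Lemma~\ref{lem:tilt} to the conditioned point, with $\eta=1/(4D)$ and no marks. It gives two points of the event at which the values of $F$ differ by at least $\|F\|_{z,i}/(4D)\ge C^{-1}B^{-N}$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:growth}
Given $\e>0$ and $p,q\ge1$, there is $\delta>0$ with the following property. Let $z$ be $(\delta,N)$-spread, let $F_1,\dots,F_p\colon\Xi\to\RR^q$ have coordinates in $V^s_z$, and let $X^0,\dots,X^p$ be discrete random vectors in $\RR^q$. Suppose that for some $\rho,\rho_0>0$
\begin{enumerate}
\item $|X^l-X^0-F_l(z)|\le\rho$ for $1\le l\le p$;
\item $I(z;X^l)\le\delta N$ for $0\le l\le p$;
\item $\rho_0\le\sum_l\|\omega\circ F_l\|_z\le e^{\lambda N}\rho$ for all unit covectors $\omega$.
\end{enumerate}
Then
$$
H(X^0)\ge q\log(\rho_0/\rho)-\e N .
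$$
\end{theorem}

\begin{proof}
View $F_l$ as a linear map from the dual of $V^s_z$ to $\RR^q$, and consider the symmetric convex bodies $K_i=K_i(z)=\sum_lF_l(\B_i(z))$. They satisfy
$$
B^{-1}K_i\subset K_{i+1}\subset e^{-\lambda}K_i .
$$
By (c), $K_0$ contains the ball of radius $\rho_0$ and $K_N$ lies in the ball of radius $\rho$. Let $W$ be an independent vector with density proportional to $e^{-|v|/(N\rho)}$. Let $Y=X^0+W$ and let $P$ be its law.

We choose constants in the following order: a small $\e_1$, the number $D$ which Lemma~\ref{lem:tilt} attaches to $\e_1$, a large $A_0$, a large integer $j$, a small $\eta$, then $m$, and finally $\delta$.

\smallskip
\emph{Almost invariance.} Mark an atom of $\xi_{i+m}$ if, for some $l$, the law of $X^l$ given this atom differs by more than $\eta$ in total variation from its law given the parent atom of $\xi_i$. Since
$$
\sum_iI\big(\xi_{i+m}(z);X^l\mid\xi_i(z)\big)\le m\delta N,
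$$
Pinsker's inequality shows that Lemma~\ref{lem:tilt} applies when $\delta$ is small. Consider $(z,i)$ for which its conclusion holds, and let $Q$ be the law of $Y$ given $\xi_i(z)$.

Let $y\in E$ and condition on $\xi_{i+m}(y)$. By (a), the law of $X^l+W$ is within $O(1/N)$ of that of $Y+F_l(z)$. Moreover $F_l(z)\in F_l(y)+\eta K_i$ with probability at least $1-\eta$. Up to $O(\eta)$, the laws of $Y$ and of $X^l+W$ do not depend on $y$. Comparing two points $y,y'\in E$, we obtain for every Borel set $S$
$$
Q(S)\le Q(S+t+2\eta K_i)+O(\eta),\qquad t=F_l(y)-F_l(y').
$$
Those of the vectors $t$ which lie in $DK_i$ have a closed convex hull containing $K_i/(pD)$. Choose $q$ of them with nearly maximal determinant. Every point of $B^jK_i$ differs by an element of $qDK_i$ from a sum of $O(B^j)$ of these vectors and their opposites. Iterating, we get for $\eta$ small
\begin{equation}\label{inv}
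Q(S)\le Q\big(S+t+(qD+1)K_i\big)+\e_1\qquad\hbox{for all }t\in B^jK_i .
\end{equation}

\smallskip
\emph{Uniformity.} Call $(z,i)$ good if the conclusion of Lemma~\ref{lem:tilt} holds, $i\ge j$ and $f^{-(i-j)}z\in G_D$. This has probability at least $1-3\e_1$. In an atom of $\xi_i$ containing a good point $z_0$, put $K=K_i(z_0)$ and $K'=K_{i-j}(z_0)$. The corresponding bodies of every other good point of this atom are within a factor $D$ of these. Let
$$
S=\Big\{v:\ P(v+DK)>A_0\,\frac{\vol K}{\vol K'}\,P(v+K'/D)\Big\}.
$$
In a translate of $K'/(4D)$ take a maximal family of points $v\in S$ with the sets $v+DK$ disjoint. Let $v_0$ be the one for which $P(v+DK)$ is least. For $j$ large all these sets lie in $v_0+K'/D$, so there are at most $\vol K'/(A_0\vol K)$ of them. It follows that $S+(qD+1)K$ fills a proportion $O(1/A_0)$ of any translate of $K'$, with a constant depending only on $q$ and $D$.

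Averaging \eqref{inv} over $t\in K'$ gives $Q(S)\le2\e_1$ for $A_0$ large. Thus, with probability at least $1-5\e_1$,
\begin{equation}\label{ratio}
\frac{P(Y+K_{i-j})}{P(Y+K_i)}\ge\frac1{A_0D^{2q}}\,\frac{\vol K_{i-j}}{\vol K_i}.
\end{equation}

\smallskip
\emph{Summation.} The left side of \eqref{ratio} is always at least $1$, and the ratio of volumes is always at most $B^{qj}$. Take logarithms, sum over $i$ and divide by $j$. For $\e_1$ small and $j$ large this gives
$$
-\EE\log P(Y+K_N)\ge\EE\log\frac{\vol K_0}{\vol K_N}-\frac{\e N}2 .
$$
On $Y+K_N$ the density of $P$ is at least $C^{-1}(N\rho)^{-q}e^{-|W|/(N\rho)}$ times the probability of the value taken by $X^0$. So the left side is at most
$$
H(X^0)+q\log(N\rho)-\EE\log\vol K_N+O(1),
$$
and the theorem follows.
\end{proof}

\section{Return times and central dimension}\label{sec:main}

\subsection{Leaves and cylinder sets}\label{sub:leaves}

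Let $\Gamma$ be a uniform set and $\e_0>0$ be small. We use Lyapunov charts \cite[Part I, \S2]{ly}. Their radii and distortions change by a factor at most $e^{\e_0}$ at each step along an orbit. In these charts vectors are written $v=(v^u,v^c,v^s)$ and carry the maximum of the norms of the three components. The maps $f^{\pm1}$ are $\e_0$-Lipschitz close to block diagonal maps, whose hyperbolic rates exceed $\lambda$ and whose central blocks have norm at most $e^{\e_0}$.

Fix a Pesin block meeting $\Gamma$ in positive measure. Ma\~n\'e's construction \cite{ma,ly} gives a partition of finite entropy with the following property. If $x$ is in the block and $\tilde x$ has the same name as $x$ at times $0,\dots,N$, then $f^j\tilde x$ lies in the half size chart at $f^jx$ for $0\le j\le N$. Names will always refer to this partition.

Let $\Lambda$ be a subset of $\Gamma$ and of the block, of positive measure and very small diameter. We work in one fixed chart containing $\Lambda$, and we may assume that its transitions to the charts at points of $\Lambda$ are $C^1$ close to translations. Through each $x\in\Lambda$ pass discs $S(x)\subset\xi^s(x)$ and $U(x)\subset\xi^u(x)$. They are graphs of slope at most $1/100$ over fixed small open balls, much larger than $\Lambda$, in the stable and unstable coordinate spaces. We write $S_x(\cdot)$ and $U_x(\cdot)$ for their parametrizations by these balls. Shrinking $\Lambda$, we assume that the conditional measures of the discs are bounded below. Two discs of the same type are equal or disjoint, so an atom contains a bounded number of them.

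\begin{lemma}\label{lem:geo}
Let $x,\tilde x\in\Lambda\cap f^{-N}\Lambda$ have the same name at times $0,\dots,N$.
\begin{enumerate}
\item If $v$ joins a point of $S(x)$ to a point of $S(\tilde x)$, then $|v^u|\le|v|/10+Ce^{-\lambda N/4}$. If $v$ joins $U(f^Nx)$ to $U(f^N\tilde x)$, the same bound holds for $|v^s|$.
\item Let $g=S_x-S_{\tilde x}$ and $g'=U_{f^Nx}-U_{f^N\tilde x}$. Then
$$
\|g\|_{C^1}+\|g'\|_{C^1}\le Ce^{O(\e_0N)}\big(\min(\inf|g|,\inf|g'|)+e^{-\lambda N/4}\big).
$$
\item If $U(x)=U(\tilde x)$ then $U(f^Nx)=U(f^N\tilde x)$. If $S(f^Nx)=S(f^N\tilde x)$ then $S(x)=S(\tilde x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbits of all the points involved stay in the charts along the orbit of $x$. The cone $|v^u|\ge|v|/20$ is forward invariant, and in it $|v^u|$ grows by $e^\lambda$ at each step. This gives (a). Item (c) is the local invariance of the unstable and stable manifolds in the charts.

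For (b), let $v_j$ be the difference of the orbits of $S_x(s)$ and $S_{\tilde x}(s)$, and let $m=\lfloor N/2\rfloor$. The vector $v_0$ is outside the backward invariant cone $|v^s|\ge|v|/20$. Hence so are all the $v_j$, and $|v_0|\le e^{O(\e_0N)}|v_m|$. If $v_m$ is in the unstable cone, then $|v_m|\le Ce^{-\lambda N/4}$. If not, no earlier $v_j$ is in it, and $|v_m|\le e^{O(\e_0N)}|v_0|$.

Now $|v_m|$ is within $Ce^{-\lambda N/4}$ of the distance from $f^mx$ to $f^m\tilde x$ in the chart, which does not depend on $s$. The same argument for $f^{-1}$ compares this distance with every value of $|g'|$. This proves (b) for the $C^0$ norms. All $C^k$ norms of $g$ and $g'$ are bounded, so the interpolation inequality $\|g\|_{C^1}\le C_k\|g\|_{C^0}^{1-1/k}$ with $k\ge1/\e_0$ completes the proof.
\end{proof}

\subsection{Entropy along an orbit}\label{sub:orbit}

From now on $\mu$ is not flat, and $q\ge1$ is the least dimension of a non-zero measurable $Df$-invariant subbundle of $E^c$.

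Fix a small $\e>0$, and $k,\chi,E'$ as in Proposition~\ref{pro:lead}. Fix a uniform set $\Gamma$, with H\"older exponent $\beta<1$. Choose $\theta>0$ and $L\ge\e$ with
\begin{equation}\label{const}
\e,L\in\theta\ZZ,\qquad\chi\theta\le\beta\lambda\e/2,\qquad\lambda L\ge12 .
\end{equation}
Last of all choose $\e_0$, and with it $\Lambda$. Put $T=L\lceil\e_0^{-1/2}\rceil$. Let $\Lambda'\subset\Lambda$ be a set of positive measure on which the forward and backward Birkhoff averages of $1_\Lambda$ converge uniformly.

Suppose that for infinitely many $n$ we are given sets $E_n\subset\Lambda'$ with $\mu(E_n)\ge n^{-2}$. For $t\in\theta\ZZ\cap[-T,L]$, each $x\in E_n$ visits $\Lambda$ at a time $n_t=tn+o(n)$, where $n_0=0$. There are only polynomially many choices for these times. So on a subset of $E_n$ of measure at least $n^{-C}$ they do not depend on $x$. Let $x$ be a random point of this subset, with law the normalized restriction $\nu$ of $\mu$. Write
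$$
x_t=f^{n_t}x,\qquad U_t=U(x_t),\qquad S_t=S(x_t),\qquad\G=U_{-T}.
$$
For $t<t'$, the disc $U_t$ is a function of $U_{t'}$ and $S_{t'}$ is a function of $S_t$. Let $[v]_\gamma$ be the dyadic cube containing $v$ whose side lies in $(e^{-\gamma n}/2,e^{-\gamma n}]$.

Between entropies, $\lesssim$ and $\approx$ mean up to an error $O(\sqrt{\e_0}\,n)$ for $n$ large, with a constant independent of $\e_0$. We say that $Y$ \emph{determines} $Z$ if $H(Z|Y)\approx0$. Between distances, $A\preceq A'$ means $A\le e^{O(\e_0n)}(A'+e^{-2n})$.

\begin{lemma}\label{lem:names}
Let $t<t'$ and let $a$ be the name of $x$ from $n_t$ to $n_{t'}$. Up to $o(n)$,
\begin{gather*}
H(a)=H(a|U_t)=H(a|S_{t'})=(t'-t)hn,\qquad H(a|U_{t'})=H(a|S_t)=0,\\
H(\xi^u_N(x_t)|U_t)=H(\xi^s_N(x_t)|S_t)=hN\quad\hbox{for }N=O(n),\\
H([x]_1|U_0)\ge d^un .
\end{gather*}
\end{lemma}

\begin{proof}
The law of $x_t$ is at most $n^C\mu$. So the mean relative entropy of its conditional measures on $\xi^u$, with respect to those of $\mu$, is $O(\log n)$. Conditioning on $U_t$ rather than on $\xi^u(x_t)$ changes entropies by $O(1)$. The last two lines now follow from \eqref{smb}, and so does $H(U_{t'}|U_t)\ge(t'-t)hn-o(n)$.

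By Lemma~\ref{lem:geo}.c, $U_{t'}$ is a function of $(a,U_t)$. Hence
$$
H(a)\ge H(a|U_t)=H(U_{t'}|U_t)+H(a|U_{t'}).
$$
We may assume that the Shannon--McMillan--Breiman theorem holds uniformly on $\Lambda$, which gives $H(a)\le(t'-t)hn+o(n)$. This proves the statements about $U$, and those about $S$ are symmetric.
\end{proof}

For $t\in L\ZZ$ let $a_t$ be the name from $n_{t-L}$ to $n_t$. For $\gamma\le1$ define the \emph{central entropy}
$$
e_t(\gamma)=H\big([U_{x_t}(0)]_\gamma\mid a_t,\G\big).
$$
Write $a=a_t$ and $b=a_{t+L}$. By Lemma~\ref{lem:geo}.b,
\begin{equation}\label{next}
H\big([S_{x_t}(0)]_\gamma\mid b,\G\big)\approx e_{t+L}(\gamma).
\end{equation}
If two points $x_t,\tilde x_t$ have the same $a$ and $b$, their difference has small stable and unstable components by Lemma~\ref{lem:geo}.a. Its length is then comparable to the distance between the two stable discs, or the two unstable discs, at the coordinate of $x_t$. By Lemma~\ref{lem:geo}.b, given $(a,b)$, the cubes of $x_t$, $U_{x_t}(0)$ and $S_{x_t}(0)$ determine each other. Lemma~\ref{lem:names} gives $I(U_t;b\mid a,\G)\approx0$. Therefore
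\begin{equation}\label{mono}
e_t(\gamma)\approx H\big([x_t]_\gamma\mid a,b,\G\big)\lesssim e_{t+L}(\gamma).
\end{equation}

The errors in \eqref{next} and \eqref{mono} are only $O(\e_0n)$, there are about $\e_0^{-1/2}$ values of $t$, and $0\le e_t(\gamma)\le O(n)$. So we can fix $t\in L\ZZ\cap(-T,0]$ such that
\begin{equation}\label{stop}
e_{t+L}(\gamma)\approx e_t(\gamma)\lesssim e_0(1)\qquad\hbox{for all }\gamma\in\chi\theta\ZZ\cap[0,1].
\end{equation}

\subsection{A lower bound for the central entropy}

\begin{proposition}\label{pro:central}
If $\e_0$ is small enough, then $e_0(1)\ge(q-O(\e))n$ for large $n$. The implied constant depends only on $f$ and $\mu$.
\end{proposition}

\begin{proof}
Let $\alpha\in\theta\ZZ$ with $\alpha\ge\e$, put $\gamma=\chi(\alpha+\e)$ and $\gamma'=\gamma+\chi\theta$, and assume $\gamma'\le1$. These intervals $[\gamma,\gamma']$ cover $[0,1]$ except for a length $O(\e)$, because $\chi\le\kappa$. By \eqref{stop} it is enough to prove
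\begin{equation}\label{window}
e_t(\gamma')-e_t(\gamma)\gtrsim(q-O(\e))\chi\theta n .
\end{equation}
Put $\sigma=e^{-\lambda\e n}$ and $\rho=e^{-\gamma'n}$. By \eqref{const}, a distance which is $\preceq\sigma^\beta e^{-\gamma n}$ is smaller than $\rho$.

\smallskip
\emph{Step 1: several futures.} Let $p=\dim V^u$. Let $x^0=x,x^1,\dots,x^p$ be conditionally independent copies of $x$, given $U_{t+\e}$ and the name from $n_t$ to $n_{t+\e}$. Write $\xx$ for this tuple. The points $y^l=x^l_t$ lie on $U_t$, at mutual distances $\preceq\sigma$. Let $b^l$ be the name of $x^l$ from $n_t$ to $n_{t+L}$, let $\bb=(b^0,\dots,b^p)$, and let $a=a_t$ be the past name of $x^0$. By Lemma~\ref{lem:names},
\begin{equation}\label{futures}
H(\bb)\lesssim\big(\e+(p+1)(L-\e)\big)hn\approx H(\bb\mid U_t).
\end{equation}
Thus $\bb$ has negligible mutual information with $(U_t,a,\G)$. In the same way, the parts of $b^1,\dots,b^p$ after time $n_{t+\e}$ have negligible mutual information with $x^0$.

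Choose a point $y_*\in\Lambda$ in each cube of level $\lambda\e$ which meets $\Lambda$, and use the one in $[y^0]_{\lambda\e}$. Let $s_*$ be its stable coordinate, and $\pi$ the projection onto the central coordinate space along $E^u_{y_*}\oplus E^s_{y_*}$. Define
$$
X^l=\pi\,S_{y^l}(s_*),\qquad
\C=\Big(\bb,\ [y^0]_{\lambda\e},\ \big([S_{y^l}(0)]_\gamma\big)_{0\le l\le p}\Big).
$$
By Lemma~\ref{lem:geo}, given $\bb$ and $y_*$, the cubes of $X^l$ and $S_{y^l}(0)$ determine each other. The argument leading to \eqref{mono} applies to each $y^l$. So, given $(a,\bb)$, the cubes of $U_{y^0}(0)$, $y^l$ and $S_{y^l}(0)$ all determine each other.

\smallskip
\emph{Step 2: independence.} By these remarks, \eqref{futures} and \eqref{next},
\begin{align*}
H\big([X^l]_{\gamma'}\mid a,\C,\G\big)&\approx e_t(\gamma')-e_t(\gamma),\\
H\big([X^l]_{\gamma'}\mid\C,\G\big)&\lesssim e_{t+L}(\gamma')-e_{t+L}(\gamma).
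\end{align*}
The second line uses that $x^l$ has law $\nu$ and the same $\G$ as $x$. With \eqref{stop} we get
\begin{equation}\label{indep}
H\big([X^l]_{\gamma'}\mid\C,\G\big)\approx e_t(\gamma')-e_t(\gamma),\qquad
I\big(a;[X^l]_{\gamma'}\mid\C,\G\big)\approx0 .
\end{equation}
Let $Z=[S_{y^0}(0)]_\gamma$. Since $(a,\bb,Z)$ determines $\C$, we also have
\begin{equation}\label{indep2}
\begin{split}
I(a;\G\mid\C)&\lesssim I(a;\G\mid\bb,Z)\\
&\le I(a;\G)+I(a;\bb\mid\G)+I(a;Z\mid\bb,\G)\approx0 .
\end{split}
\end{equation}
The three terms are small by Lemma~\ref{lem:names}, \eqref{futures} and \eqref{stop} respectively.

\smallskip
\emph{Step 3: holonomies are translations.} We claim that $X^l-X^0$ varies by at most $\rho$ among tuples with the same $(a,\C)$. Write
$$
X^l-X^0=\pi\big(S_{y^l}(s_*)-y^l\big)+\pi\big(y^l-y^0\big)+\pi\big(y^0-S_{y^0}(s_*)\big).
$$
Each term is the increment of $\pi$ along a disc, between two points at distance $\preceq\sigma$ from $y_*$. There the derivative of $\pi$ along the disc is $\preceq\sigma^\beta$. For two such tuples, Lemma~\ref{lem:geo} shows that the endpoints, and the discs in the $C^1$ norm, differ by $\preceq e^{-\gamma n}$. So the increments differ by $\preceq\sigma^\beta e^{-\gamma n}$, which proves the claim.

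\smallskip
\emph{Step 4: the translations have finite rank.} Let $z=x^0_{t-\alpha}$, $i=n_t-n_{t-\alpha}$ and $j=n_{t+\e}-n_t$. Let $\bar\xx$ be a reference tuple with the same $S(z)$ and $\bb$ as $\xx$. Then $(\bar y^0,y^0,\bar y^l)$ is a triple of depth $(i,j)$. By Propositions~\ref{pro:rank} and~\ref{pro:lead}, the vector
$$
\Delta=\Delta_{\bar y^0}(y^0,\bar y^l)
$$
has length $\preceq e^{-\gamma n}$.

This vector joins $S(\bar y^l)$ to $U(y^0)$. So does the vector $v=(S_{y^l}-S_{\bar y^l})(s)$, where $s$ is the stable coordinate of $y^l$. Thus $v-\Delta$ is the sum of a chord of $U(y^0)$ and a chord of $S(\bar y^l)$. We have $v^s=0$, and $v^u$ is controlled by Lemma~\ref{lem:geo}.a. Comparing components shows that $v$ and both chords have length $\preceq|\Delta|$. By Lemma~\ref{lem:geo}.b,
\begin{equation}\label{close}
\|S_{y^l}-S_{\bar y^l}\|_{C^1}\preceq e^{-\gamma n}.
\end{equation}
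Also $|y^0-\bar y^0|\preceq\sigma$. It follows that $(S(z),\bb)$ determines $\C$.

Suppose now that $\xx$ and $\bar\xx$ also have the same $\C$. Then $X^0=\bar X^0$. By \eqref{close} we may replace $s_*$ by $s$ in $X^l-\bar X^l$, and then drop the two chords, with an error $\preceq\sigma^\beta e^{-\gamma n}$. Proposition~\ref{pro:rank}.b gives
\begin{equation}\label{F}
X^l-X^0=F_l(z)+O(\rho),\qquad
F_l(z)=\bar X^l-\bar X^0+\pi\,\Theta_{\bar y^0}(f^iz,\bar y^l).
\end{equation}
The coordinates of $F_l$ belong to $V^s_z$. The restriction of $\pi$ to $E^c_{\bar y^0}$ has a bounded inverse.

\smallskip
\emph{Step 5: non-degeneracy.} Call a tuple non-degenerate if the symmetric convex hull of the $p$ functionals $\langle x^l_{t+\e},x^0_{t+\e}\rangle$ on $V^u$ contains the ball of radius $e^{-\e\chi\theta n}$. This has probability at least $1-\e$ when $\e_0$ is small.

Indeed, let $N'=\lfloor\e\chi\theta n/(4p\log B)\rfloor$ and condition on $x^0,\dots,x^{l-1}$. By Lemma~\ref{lem:names} and Markov's inequality, with probability close to $1$ the point $x^l_{t+\e}$ is $(\delta,N')$-spread in its unstable atom, with $\delta$ as small as we wish. Apply Lemma~\ref{lem:remez} to a unit function annihilated by the previous functionals. With high probability the new functional is at distance at least $B^{-2N'}$ from their span. So the determinant of the $p$ functionals is at least $B^{-2pN'}$. They are bounded, and the claim follows.

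Let $\Pi$ be the orthogonal projection onto a $q$-dimensional subspace of $\pi E'_{\bar y^0}$. If $\bar\xx$ is non-degenerate, Proposition~\ref{pro:lead} gives, for unit covectors $\omega$ on this subspace,
\begin{equation}\label{size}
e^{-(\gamma+\e\chi\theta)n-o(n)}\le\sum_l\|\omega\circ\Pi F_l\|_z\le e^{-\gamma n+o(n)} .
\end{equation}

\smallskip
\emph{Step 6: conclusion.} We cannot condition on both $\G$ and $S(z)$, since together they may determine $z$. So let $\xx^*$ be a conditionally independent copy of $\xx$ given $(a,\C)$, with corresponding point $z^*$, and condition on $(\C,\G,S(z^*))$. By Step~3 and \eqref{F},
$$
X^l-X^0=F_l(z^*)+O(\rho),
$$
where $F_l$ is built from any reference tuple with the given values of $\C$ and $S(z^*)$. With probability at least $1-\e$ this tuple can be taken non-degenerate. By \eqref{indep},
$$
I\big(z^*;[X^l]_{\gamma'}\mid\C,\G,S(z^*)\big)\le I\big(a;[X^l]_{\gamma'}\mid\C,\G\big)\approx0 .
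$$
Let $N=\lceil2\chi\theta n/\lambda\rceil$. By \eqref{indep2} we have $I(\xx^*;\G\mid\C)\approx0$, and $\xx^*$ has the law of $\xx$. Hence
\begin{align*}
H\big(\xi^s_N(z^*)\mid\C,\G,S(z^*)\big)&\approx H\big(\xi^s_N(z)\mid\C,S(z)\big)\\
&\approx H\big(\xi^s_N(z)\mid\bb,S(z)\big)\approx hN .
\end{align*}
For the last relation, recall that $S(z)$ determines $b^0$ and that the rest of $\bb$ has negligible mutual information with $x^0$.

Given $\delta>0$, take $\e_0$ small. By Markov's inequality, on a set of conditioning values of probability at least $1-2\e$, the point $z^*$ is $(\delta,N)$-spread, its mutual information with each $[X^l]_{\gamma'}$ is at most $\delta N$, and \eqref{size} holds. For these values apply Theorem~\ref{thm:growth} to the images under $\Pi$ of the centers of the cubes $[X^l]_{\gamma'}$. The conditional entropy of $[X^0]_{\gamma'}$ is then at least $(q-O(\e))\chi\theta n$. Together with \eqref{indep} this proves \eqref{window}.
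\end{proof}

\subsection{The recurrence rate}

We can now prove the main result. Recall that $q\ge1$ is the least dimension of a non-zero measurable $Df$-invariant subbundle of $E^c$.

\begin{theorem}\label{thm:main}
Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold and $\mu$ an ergodic measure which is not flat. Then for $\mu$-almost every $x$
$$
d^u+d^s+q\le\underline R(x)\le\underline d_\mu(x).
$$
If $\mu$ has only one zero exponent, or more generally if $E^c$ has no proper measurable invariant subbundle, then both limits in \eqref{rates} exist and
$$
R(x)=d_\mu(x)=d^u+d^s+\dim E^c\qquad\hbox{for $\mu$-almost every }x.
$$
\end{theorem}

\begin{remark}
1) Non-flatness cannot be dropped. The product of a hyperbolic toral automorphism with a circle diffeomorphism is flat, and with the circle maps of \cite{sad} the product measure is not exact dimensional.

2) In general $q$ cannot be replaced by $\dim E^c$. Multiplying by the identity map and a Dirac mass enlarges $E^c$, and changes neither the dimension nor non-flatness. For reducible $E^c$ we do not determine the exact value of the dimension.
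\end{remark}

\begin{proof}
We have $\underline R\le\underline d_\mu$ and $\overline R\le\overline d_\mu$ almost everywhere \cite{bs}. In view of \eqref{LY}, only the lower bound on $\underline R$ has to be proved. The hypothesis and the bound are the same for $f$ and $f^{-1}$, so we let $\tau_r$ and $\underline R$ refer to $f^{-1}$. The function $\underline R$ is invariant, hence almost everywhere constant.

This constant is positive, by a known argument (see \cite{s}). Take a finite partition of positive entropy such that the $r$-neighborhood of its boundary has measure $O(r)$. By the Borel--Cantelli lemma, the cylinder of length $n$ around a typical point contains a ball of radius $e^{-Cn}$ around it. The theorem of Ornstein and Weiss \cite{ow} then gives $\underline R>0$.

Let $d>\underline R$. In the setting of Section~\ref{sub:orbit}, put
$$
E_n=\{x\in\Lambda':\ n^2\le\tau_{e^{-n}}(x)\le e^{dn}\}.
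$$
Almost every point of $\Lambda'$ lies in infinitely many $E_n$, so $\mu(E_n)\ge n^{-2}$ for infinitely many $n$. Let $Z=[x]_1$ and $m=\tau_{e^{-n}}(x)$. Since $m\ge n^2$, the disc $\G$ and the number $m$ locate $f^{-m}x$, and therefore $x$, within $O(e^{-n})$. Thus
\begin{equation}\label{code}
H(Z\mid\G)\le dn+O(1).
\end{equation}

Next we bound this entropy from below. Let $a=a_0$ and $b=a_L$. Let $\tilde x$ be a conditionally independent copy of $x$ given $Z$, with future name $\tilde b$. The pair $(U_0,\tilde b)$ leaves only boundedly many possibilities for $Z$. Indeed, the difference $v$ of two possible values of $x$ satisfies $|v^u|=|v|$. It is also within $O(e^{-n})$ of a vector to which Lemma~\ref{lem:geo}.a applies, so $|v|=O(e^{-n})$. By Lemma~\ref{lem:names},
$$
H(b\mid Z)=H(\tilde b\mid Z,U_0)=H(\tilde b,Z\mid U_0)-H(Z\mid U_0)\lesssim Lhn-d^un .
$$
In the same way $H(a\mid Z)\lesssim Lhn-d^sn$. Since $H(a,b\mid\G)\approx2Lhn$, relation \eqref{mono} and Proposition~\ref{pro:central} give
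\begin{align*}
H(Z\mid\G)&=H(a,b\mid\G)-H(a,b\mid Z,\G)+H(Z\mid a,b,\G)\\
&\gtrsim(d^u+d^s)n+e_0(1)\ \ge\ (d^u+d^s+q-O(\e))n .
\end{align*}
Comparing with \eqref{code}, and letting first $\e_0$ and then $\e$ tend to zero, we get $d\ge d^u+d^s+q$.
\end{proof}

On a one-dimensional unstable manifold, $d^u$ is the entropy divided by the exponent \cite{ly}. This yields the analogue of Young's formula.

\begin{corollary}\label{cor:three}
If $\dim M=3$ and $\mu$ is not flat, then its exponents are $\lambda^u>0>\lambda^s$ and zero, and almost everywhere
$$
R(x)=d_\mu(x)=1+h\Big(\frac1{\lambda^u}-\frac1{\lambda^s}\Big).
$$
\end{corollary}

\subsection{Contact diffeomorphisms}

\begin{theorem}\label{thm:contact}
Let $f$ preserve a contact structure $\mathcal H$ on a closed manifold of dimension $2m+1$. Suppose that the exponent of the ergodic measure $\mu$ on $TM/\mathcal H$ is zero and that the other exponents are not. If $\lceil d^u\rceil+\lceil d^s\rceil>m$, then $\mu$ is not flat, and so $R=d_\mu=d^u+d^s+1$ almost everywhere.
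\end{theorem}

\begin{proof}
Let $\vartheta$ be a local contact form. Along $W^s(x)$ tangent vectors are contracted exponentially, while the action on $TM/\mathcal H$ is subexponential. So $W^s(x)$, and likewise $W^u(x)$, is tangent to $\mathcal H$. Both are then Legendrian, and $d\vartheta$ is a non-degenerate pairing between $E^s_x$ and $E^u_x$.

Let $\Lambda$ be any set of positive measure, which we may shrink to lie in a uniform set with H\"older exponent $\beta<1$. Fix $0<\zeta<\beta/(2m)$. For typical $x\in\Lambda$, identify the local leaves with $E^s_x$ and $E^u_x$ by projection. The set $\Lambda\cap W^s_\delta(x)$ has $\mu^s_x$ measure $\delta^{d^s+o(1)}$. By \eqref{smb}, its part within $\delta^{1+\zeta}$ of a subspace of dimension $p<d^s$ has measure at most
$$
\delta^{-\zeta p+(1+\zeta)d^s+o(1)},
$$
which is much smaller. So $\Lambda\cap W^s_\delta(x)$ contains $\lceil d^s\rceil$ points, each at distance at least $\delta^{1+\zeta}$ from the span of the previous ones. Choose $\lceil d^u\rceil$ points of $\Lambda\cap W^u_\delta(x)$ in the same way.

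Since $\lceil d^u\rceil+\lceil d^s\rceil>m$, the two spans contain unit vectors whose pairing is bounded below. These vectors are combinations of the chosen points with coefficients $O(\delta^{-1-m\zeta})$. Hence two of the chosen points satisfy
$$
|d\vartheta(y,z)|\ge C^{-1}\delta^{2+2m\zeta}.
$$

Suppose that $W^u_{\sqrt\delta}(y)$ and $W^s_{\sqrt\delta}(z)$ come within $\delta^3$ of each other. Close the quadrilateral with a segment of that length. The integral of $\vartheta$ along this loop is $O(\delta^3)$. The four sides have length $O(\delta)$ and make angles $O(\delta^\beta)$ with $E^s_x$ or $E^u_x$. By Stokes' theorem the integral is therefore $\pm d\vartheta(y,z)+O(\delta^{2+\beta})$. This is impossible for small $\delta$.
\end{proof}

\begin{corollary}\label{cor:contact}
Every ergodic measure of positive entropy of a $C^\infty$ contact diffeomorphism of a closed three-manifold is exact dimensional. If it is not hyperbolic, which is always the case when a contact form is preserved, then almost everywhere
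$$
R(x)=d_\mu(x)=1+\frac{2h}{\lambda^u}.
$$
\end{corollary}

\begin{proof}
If the exponents on $\mathcal H$ are $\lambda_1$ and $\lambda_2$, the third one is $\lambda_1+\lambda_2$. By Ruelle's inequality there are exponents of both signs, so $\lambda_1,\lambda_2\ne0$. If $\lambda_1+\lambda_2\ne0$ the measure is hyperbolic and we use \cite{bps}. Otherwise $d^u=d^s=h/\lambda^u>0$, and Theorem~\ref{thm:contact} applies with $m=1$.
\end{proof}

This covers the time one map of the geodesic flow of any closed surface. In negative curvature that map has many invariant measures which are not invariant under the flow: every aperiodic ergodic system of smaller entropy embeds in it \cite{qs}.

\begin{corollary}
Let $f$ be the time one map of the geodesic flow of a closed surface of curvature $-1$. If $K$ is a closed $f$-invariant set with $h_{\rm top}(f|K)>0$, then its Hausdorff and box dimensions both equal $1+2h_{\rm top}(f|K)$.
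\end{corollary}

\begin{proof}
The lower bound follows from Corollary~\ref{cor:contact} and the variational principle. For the upper bound, cover $K$ by at most $e^{2n(h_{\rm top}(f|K)+o(1))}$ Bowen balls of small radius for the times $-n,\dots,n$. Each of them lies within $O(e^{-n})$ of a bounded arc of an orbit of the flow, so it is covered by $O(e^n)$ balls of radius $e^{-n}$.
\end{proof}

\section{Appendix: jets and normal forms}

We recall the normal form theorem and deduce Proposition~\ref{pro:rank}. On a stable Oseledets space, give each coordinate adapted to the Oseledets splitting a weight equal to the modulus of its exponent. The weight of a polynomial is the largest total weight of its monomials. A polynomial map is \emph{sub-resonant} if each component has weight at most that of the corresponding coordinate; constant terms are allowed. Composition with such a map does not increase weights.

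\begin{theorem}[Kalinin and Sadovskaya \cite{ks2}]\label{thm:nf}
Let $g$ be a $C^\infty$ diffeomorphism of a closed manifold with an ergodic measure. On a set of full measure there is a measurable family of diffeomorphisms $\Phi_x\colon W^s(x)\to E^s_x$, of any prescribed finite smoothness and with $\Phi_x(x)=0$, such that $\Phi_{gx}\circ g\circ\Phi_x^{-1}$ and, for $y\in W^s(x)$, $\Phi_y\circ\Phi_x^{-1}$ are sub-resonant polynomial maps.
\end{theorem}

Consequently the polynomials in $\Phi_x$ of weight at most $w$ form a finite dimensional space of functions on the leaf. This space depends only on the leaf and is equivariant under $g$.

\begin{proof}[Proof of Proposition~\ref{pro:rank}]
Let $M_0=M$, and let $M_{l+1}$ be the bundle of planes of dimension $\dim E^u$ in $TM_l$. These are closed manifolds, and $f$ lifts to each of them. The manifold $W^u(x)$ lifts too, by taking tangent planes repeatedly. Its lift to $M_k$ has a point $\hat x$ above $x$, which records the $k$-jet of $W^u(x)$ at $x$. The map $x\mapsto\hat x$ is equivariant and carries $\mu$ to an ergodic measure.

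By induction on $l$, the tangent plane $P$ of the lift to $M_l$ is the whole unstable space there. Indeed, the fibre of $M_{l+1}$ has tangent space $\mathrm{Hom}(P,TM_l/P)$, whose exponents are less than $-\lambda$. It follows that $W^s(\hat x)$ is open in the preimage of $W^s(x)$.

Take a compact set of measure greater than $1/2$ on which $x\mapsto\hat x$ and the local stable manifolds of $x$ and $\hat x$ are continuous. Two typical points $x,y$ of one stable leaf visit this set simultaneously at arbitrarily large times. At such times their lifts are so close that they lie on one local stable manifold. Hence $\hat y\in W^s(\hat x)$.

Apply Theorem~\ref{thm:nf} on $M_k$, with $w$ so large that all polynomials of degree at most $k$ have weight at most $w$. Let $V^s_x$ be the space of functions $y\mapsto F(\hat y)$ on $\xi^s(x)$, where $F$ has weight at most $w$, modulo those which are $\mu^s_x$-almost surely constant. If $F$ is almost surely constant on $\xi^s(x)$, then $F\circ f$ is almost surely constant on $\xi^s(f^{-1}x)$. So the dimension of the space of such $F$ is monotone along orbits, hence constant. Therefore $f$ induces isomorphisms $V^s_x\to V^s_{f^{-1}x}$.

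Modulo constants, a polynomial of bounded weight is determined by a jet of bounded order at $\hat x$. So $V^s_x$ is an equivariant subquotient of the space of jets of functions on $M_k$ vanishing at $\hat x$. It inherits a norm $\|\cdot\|^0_x$ for which the cocycle and its inverse are bounded. Its exponents are sums of stable exponents of the lift, so they are less than $-\lambda$. The norm
$$
\|F\|_x=\sup_{i\ge0}e^{\lambda i}\|F\circ f^i\|^0_{f^{-i}x}
$$
satisfies (a).

For (b), let $\check z$ denote the $k$-jet of $W^s(z)$, in the analogous tower for $f^{-1}$. In exponential coordinates at $x$, replace $W^u(y)$ and $W^s(z)$ by the graphs of their Taylor polynomials of degree $k$ at $y$ and $z$. By the implicit function theorem, the central gap between these two graphs is a function $\Psi_x(\hat y,\check z)$ which is smooth near $(\hat x,\check x)$. On a uniform set it differs from $\Delta_x(y,z)$ by $O\big((d(x,y)+d(x,z))^{k+1}\big)$.

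Restrict $\Psi_x$ to $W^s(\hat x)\times W^u(\check x)$ and take its Taylor polynomial of degree $k$ in the normal coordinates. When $\hat y=\hat x$ or $\check z=\check x$, the function $\Psi_x$ vanishes to order $k+1$. So every monomial involves both variables, and the polynomial defines a tensor $\Theta_x\in V^s_x\otimes V^u_x\otimes E^c_x$. The normal coordinates themselves belong to $V^s_x$ and $V^u_x$. By (a), on a triple of depth $(i,j)$ they are $O(e^{-\lambda i})$ and $O(e^{-\lambda j})$. Taylor's formula gives (b).
\end{proof}

\end{document}
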